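\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Sig}{Sig}

\begin{document}

\title[Sturm-Liouville problems without definiteness]{Sturm-Liouville problems without definiteness: inverse uniqueness with application to Atkinson type}
\author{Claude}
\date{Autonomous unpublished manuscript}

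\begin{abstract}
We study the regular equation $-(py')'+qy=\lambda wy$, where $1/p$, $q$ and $w$ are real and integrable and may all change sign arbitrarily. Parts of such an equation can cancel each other and leave no trace in the spectral data. We prove that nothing else is lost: the normalized transfer matrix determines an explicit path in $\R^3$, built from the coefficients, exactly up to tree-like cancellation. This extends the uniqueness theorems of Borg, Marchenko and Krein to equations with no definiteness of any kind. As an application, we show that a problem with separated boundary conditions has finite spectrum, or spectrum equal to $\C$, if and only if cancellation reduces it to a problem equivalent to one of Atkinson type, that is, to a discrete problem. In particular, if $p$ is finite almost everywhere, then a problem with one eigenvalue has infinitely many. The proof rests on a monotonicity formula for the area of discs in a space of maps from the circle to hyperbolic $3$-space. The cancellation theorem fails for complex coefficients and in dimension two.
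\end{abstract}

\maketitle

\noindent{\it Keywords}: non-definite Sturm-Liouville problem; inverse problem; finite spectrum; Atkinson type; tree-like path.

\noindent{2020 {\it Mathematics Subject Classification}}: 34B24, 34A55, 34B09, 39A12.

\section{Introduction}

Sturm-Liouville equations whose coefficients vanish or change sign arise from two simple models. The first is a light thread loaded with finitely many beads. Its normal modes satisfy a finite recurrence of the form
\begin{equation}\label{discrete}
-P_j(y_{j+1}-y_j)+P_{j-1}(y_j-y_{j-1})+Q_jy_j=\lambda W_jy_j .
\end{equation}
Atkinson \cite{Atk} observed that \eqref{discrete} is a special case of the Sturm-Liouville differential equation. One lets $1/p$ vanish on intervals that represent the beads, and lets $q$ and $w$ vanish on the intervals between them. Such equations are said to be of Atkinson type.

The second model is a layered medium with permeability $1/p$ and permittivity $w$, idealized as independent of the frequency. The field satisfies $-(py')'=\lambda wy$, and in a negative-index material both coefficients are negative. If a slab is followed by its mirror image with both signs reversed, then every wave passes as though neither slab were there \cite{PR}. No spectral measurement detects the pair. Such pairs can be nested inside one another, even infinitely often.

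Both models are covered by the equation
\begin{equation}\label{SL}
-(py')'+qy=\lambda wy\quad\text{on }[a,b],\qquad r:=1/p,\ q,\ w\in L^1((a,b),\R),
\end{equation}
with a separated boundary condition
\begin{equation}\label{BC}
A_1y(a)+A_2(py')(a)=0,\qquad B_1y(b)+B_2(py')(b)=0,
\end{equation}
where $A,B\in\R^2\setminus\{0\}$. We assume nothing about the signs or the zeros of $r$, $q$ and $w$.

The models raise two questions. Is the cancellation in the second model the only way to hide part of an equation? Is the first model, up to cancellation, the only source of finite spectrum? We answer both in the affirmative. The answers are expressed through the \emph{mass path}
\[
\Gamma(t)=\int_a^t w\,uu^T,
\]
where $u=(u_1,u_2)^T$ is the standard pair of solutions for $\lambda=0$. An interval on which $\Gamma$ retraces itself completely, in the sense of Hambly and Lyons \cite{HL}, is called a \emph{fold}. Our results are the following.
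\begin{itemize}
\item[(a)] Two equations have the same normalized transfer matrix if and only if their mass paths agree, up to parametrization, after the folds are removed (Theorem \ref{unique}). If $rw\neq0$ a.e.\ and there are no folds, then the Weyl function determines the equation up to a Liouville transformation. Two spectra do the same up to a constant factor (Theorem \ref{weyl}).
\item[(b)] The spectrum of \eqref{SL}--\eqref{BC} is finite or equal to $\C$ if and only if, after the folds are removed, the equation is equivalent to a possibly empty one of Atkinson type (Theorem \ref{finite}). Corollary \ref{count} separates the two cases and counts the eigenvalues.
\item[(c)] If $p$ is finite a.e., then the spectrum is infinite and discrete unless the whole of $[a,b]$ is a fold (Corollary \ref{infinite}).
\end{itemize}

Earlier work falls into three groups. Uniqueness for a nonnegative weight goes back to Borg \cite{Borg}, Marchenko \cite{Mar} and Krein (see \cite{KK}), and its general form is the theorem of de Branges \cite{dB}. Weights of arbitrary sign were treated by Bennewitz, Brown and Weikard \cite{BBW} and by Eckhardt and Kostenko \cite{EK}. There the left side of \eqref{SL} is positive and supplies a Hilbert space. Freiling and Yurko \cite{FY} treat finitely many turning points of prescribed type by asymptotic methods. We know of no earlier uniqueness theorem in which $p$ and $w$ both change sign arbitrarily.

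Concerning existence of eigenvalues, Atkinson and Mingarelli \cite{AM} found the asymptotics for $p>0$ and arbitrary $w$; see also \cite{BV}. When $p$ changes sign too, the spectrum can fill the plane. Mingarelli \cite{Min} gave a necessary and sufficient condition for this to happen in the Dirichlet problem with $q=0$. Corollary \ref{count} describes the structure of all such equations.

Concerning finite spectrum, Kong, Wu and Zettl \cite{KWZ} constructed problems of Atkinson type with any given number of eigenvalues, and Kong, Volkmer and Zettl \cite{KVZ} identified them with matrix problems. Ren and Zhu \cite{RZ} extended this reduction to every dimension and used it to describe the singularities of the $n$-th eigenvalue. These papers start from the Atkinson form. Result (b) is the converse for real scalar equations.

Without definiteness, the Weyl function need not be a Herglotz function, and the solutions have no known asymptotics. We therefore argue geometrically. Two equations with the same transfer matrix form a closed loop. On the circle $|\lambda|=R$ this becomes a loop of length $O(\sqrt R)$ in a space of maps from the circle to hyperbolic space, so it bounds a disc of area $O(R)$. We show that, unless the loop cancels, the least area divided by $R$ grows at least like $\log R$. This is a contradiction.

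Some of the tools are borrowed. Tree-like paths, and the use of hyperbolic geometry to study them, come from \cite{HL}; see also \cite{BG}. Testing a path by its unitary developments is an idea of \cite{CL}. The view of matrix factorization as a Dirichlet problem appears in \cite{Don}, and the trace estimate in Lemma \ref{key} is in the spirit of Li's dimension count for harmonic functions \cite{Li}. The main new ingredient is the area inequality in Proposition \ref{area}.

Section 2 introduces mass paths and their reduction. Section 3 contains the geometry: the space of maps in Subsection 3.1, the area inequality in Subsection 3.2, and a holonomy estimate in Subsection 3.3. The uniqueness theorems are proved in Section 4 and applied to finite spectrum in Section 5. Section 6 compares the results with the definite, complex and vector cases.

\bigskip
\noindent\textbf{Notation.}
We write $I$ for the unit matrix, $\|\cdot\|$ for the operator norm of a matrix, and
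\[
E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad F=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad J=F-E .
\]
The Pauli matrices are $\sigma_1=E+F$, $\sigma_2=iJ$ and $\sigma_3=\mathrm{diag}(1,-1)$. The unit circle $\T=\{z=e^{i\theta}\}$ carries the measure $d\theta/2\pi$. By $\mathcal E$ we denote the ring of entire functions $f$ that are real on $\R$ and satisfy $|f(\lambda)|\le Ce^{C\sqrt{|\lambda|}}$ for some $C$. By Hadamard's theorem, a nonzero $f\in\mathcal E$ is determined by its zeros up to a constant factor. In particular, it is a polynomial if it has finitely many zeros.

\section{Space of Sturm-Liouville equations and their mass paths}

Let $\Omega$ be the set of all triples $\omega=(r,q,w)$ of real integrable functions on a compact interval $[a,b]$, which may depend on $\omega$. With $v=py'$, equation \eqref{SL} means $y'=rv$, $v'=(q-\lambda w)y$. Its fundamental matrix is given by
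\[
\Phi'=\bigl(rE+(q-\lambda w)F\bigr)\Phi,\qquad\Phi(a,\lambda)=I,
\]
and $T(\lambda)=\Phi(b,\lambda)$ is the \emph{transfer matrix}. We have $\det T=1$. The entries of $T$ lie in $\mathcal E$, by Gronwall's inequality after conjugation with $\mathrm{diag}(|\lambda|^{1/4},|\lambda|^{-1/4})$. The eigenvalues of \eqref{SL}--\eqref{BC} are the zeros of
\[
\Delta(\lambda)=B^TT(\lambda)JA .
\]
The spectrum is the set of these zeros, and multiplicity means the order of the zero.

Equations can be placed one after another, and their transfer matrices then multiply. The \emph{reversal} of $\omega$ is $-\omega(-t)$ on $[-b,-a]$. Its solutions are those of $\omega$ run backwards, and its transfer matrix is $T^{-1}$.

Put $U(t)=\Phi(t,0)$, and let $u(t)^T\neq0$ be the first row of $U(t)$. The mass path $\Gamma(t)=\int_a^twuu^T$ takes values in the space of real symmetric $2\times2$ matrices. Since $U^{-1}FU=Juu^T$, the matrix $V=U^{-1}\Phi$ satisfies
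\begin{equation}\label{V}
V'=-\lambda J\Gamma'V,\qquad V(a,\lambda)=I .
\end{equation}
We call $V(b,\lambda)=T(0)^{-1}T(\lambda)$ the \emph{normalized transfer matrix}.

A continuous path $\gamma$ of bounded variation on $[a,b]$, with values in a finite-dimensional space, is \emph{tree-like} if there is a continuous function $H\ge0$ with $H(a)=H(b)=0$ such that
\begin{equation}\label{height}
|\gamma(t)-\gamma(s)|\le H(s)+H(t)-2\min_{[s,t]}H\qquad(s\le t).
\end{equation}
The right side is a pseudo-metric whose quotient space is a real tree. Thus $\gamma$ is the image of a closed walk in a tree. The \emph{signature} of $\gamma$ is the family of all iterated integrals
\[
\int_{t_1<\dots<t_n}d\gamma_{i_1}(t_1)\cdots d\gamma_{i_n}(t_n),\qquad n\ge1 .
\]

\begin{lemma}[Hambly and Lyons \cite{HL}]\label{HLlemma}
A path is tree-like if and only if its signature vanishes. Two paths have the same signature if and only if the first, followed by the second run backwards, is tree-like.
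\end{lemma}

Paths with the same signature are called \emph{equivalent}, written $\gamma\sim\tilde\gamma$. The equivalence classes form a group under concatenation \cite{HL}. By the Peano--Baker series for \eqref{V}, the normalized transfer matrix depends only on the class of $\Gamma$.

A \emph{fold} of $\omega$ is a subinterval on which $\Gamma$ is tree-like. The transfer matrix across a fold does not depend on $\lambda$. For example, an interval is a fold if $r,q,w$ are odd about its midpoint. We call $\omega$ \emph{reduced} if $w=0$ a.e.\ on every fold. Likewise, a path is \emph{reduced} if all its tree-like subpaths are constant.

\begin{lemma}\label{reduce}
$(1)$ Every $\omega\in\Omega$ has a countable family of non-overlapping folds such that replacing $w$ by $0$ on them gives a reduced equation $\omega^\flat=(r,q,w^\flat)$. Moreover, $\Gamma^\flat\sim\Gamma$, and the transfer matrix is unchanged.

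$(2)$ Two equivalent reduced paths with the same starting point have the same arc-length parametrization.
\end{lemma}

\begin{proof}
(1) Let $\Sig(t)$ be the signature of $\Gamma|_{[a,t]}$. It is continuous in $t$, and $[s,t]$ is a fold if and only if $\Sig(s)=\Sig(t)$. Call a closed set $Z$ with $\{a,b\}\subset Z\subset[a,b]$ admissible if every component of $[a,b]\setminus Z$ is the interior of a fold.

The intersection of a chain of admissible sets is admissible. Indeed, let $(s,t)$ be a component of its complement. By compactness, each $[s+\delta,t-\delta]$ misses some member of the chain. Hence there are folds with endpoints arbitrarily close to $s$ and $t$, and $\Sig(s)=\Sig(t)$. By Zorn's lemma there is a minimal admissible set $Z$.

Put $w^\flat=w\mathbf 1_Z$; this does not affect $U$. Removing $w$ from finitely many of the complementary intervals does not change $\Sig$ on $Z$. Passing to the limit in $L^1$ gives $\Sig^\flat=\Sig$ on $Z$. In particular $\Gamma^\flat\sim\Gamma$, and $T$ is unchanged. Any fold of $\omega^\flat$ can be enlarged to a fold $[s,t]$ of $\omega^\flat$ with $s,t\in Z$. Then $Z\setminus(s,t)$ is admissible, so $Z\cap(s,t)=\emptyset$ and $w^\flat=0$ on $(s,t)$.

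(2) Parametrize both paths by arc length. The first followed by the reverse of the second satisfies \eqref{height}, and so factors through the associated tree. If two times give the same point of the tree, the path between them is tree-like. Hence each of the two paths lifts injectively to the tree. The lifts have the same endpoints, so they run through the same arc.
\end{proof}

We call $\omega^\flat$ a \emph{reduction} of $\omega$.

\section{Properties of spanning discs}

This section does not involve the differential equation. The constants $C$ in it are absolute unless indicated otherwise.

\subsection{Maps from the circle to hyperbolic space}
Let $\mathfrak p$ be the space of traceless Hermitian $2\times2$ matrices with the inner product $\frac12\tr(XX')$. The Pauli matrices form an orthonormal basis of $\mathfrak p$. Let $\HH$ be the set of positive definite $2\times2$ matrices of determinant $1$, with the metric $\frac12\tr\bigl((h^{-1}dh)^2\bigr)$. This is hyperbolic $3$-space, and its real matrices form a hyperbolic plane $\HH_0$. Each $h\in\HH$ has the form $\cosh\ell\,I+\sinh\ell\,X$, where $X\in\mathfrak p$ is a unit vector and $\ell=\log\|h\|$ is the distance from $I$.

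For $\alpha\ge0$, define $\psi_\alpha:\HH\to\HH$ by multiplying the traceless part of $h$ by $e^{-\alpha}$. This is the radial flow $\dot\ell=-\tanh\ell$, so it moves points with speed at most $1$. Its differential preserves the radial and transversal directions, and multiplies lengths by
\begin{equation}\label{stretch}
\exp\Bigl(-\int_0^\alpha\frac{d\alpha'}{\cosh^2\ell(\alpha')}\Bigr)\le1\quad\text{radially},\qquad e^{-\alpha}\quad\text{transversally}.
\end{equation}

Let $\mathcal W$ be the real Banach algebra of $2\times2$ matrix functions on $\T$ with real, absolutely summable Fourier coefficients. Put
\begin{align*}
\X&=\{h\in\mathcal W:\ h(z)\in\HH\text{ for all }z\in\T\},\\
\mathcal G&=\{M\in\mathcal W:\ M\text{ extends analytically to }|z|<1,\ \det M\equiv1\}.
\end{align*}
By the Wiener--L\'evy theorem, $\X$ is a smooth graph over the closed subspace of $\mathfrak p$-valued elements of $\mathcal W$.

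\begin{lemma}\label{factor}
Every $h\in\X$ can be written as $h=M^*M$ with $M\in\mathcal G$. The factor $M$ is unique up to left multiplication by $\SO(2)$, and the factor with $M(0)>0$ depends smoothly on $h$.
\end{lemma}

\begin{proof}
We use the theorem of Gohberg and Krein \cite{GK}: a positive definite matrix function with absolutely summable Fourier series equals $M^*M$, where $M^{\pm1}$ are analytic in the disc and have absolutely summable Taylor series. This $M$ is unique up to a constant unitary factor on the left.

Normalize it by $M(0)>0$. Since $\det M$ has no zeros and has modulus one on $\T$, it equals $1$. Uniqueness, applied to $\overline{M(\bar z)}$, shows that $M$ has real coefficients. The derivative of $M\mapsto M^*M$ sends $\xi M$ to $M^*(\xi+\xi^*)M$. The map $\xi\mapsto\xi+\xi^*$ takes the traceless analytic elements of $\mathcal W$ onto the $\mathfrak p$-valued ones, and its kernel is $\R J$, the Lie algebra of $\SO(2)$. Smoothness now follows from the inverse function theorem.
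\end{proof}

The quantities
\[
h_0=M(0)^TM(0)\in\HH_0,\qquad Y=M(0)^{-1}\frac{dM}{dz}(0)\in\mathfrak{sl}_2(\R)
\]
do not depend on the choice of factor and are smooth functions on $\X$. We call $h_0$ the \emph{centre} of $h$. For computations at a given point $h$, we choose the factor so that
\begin{equation}\label{adapted}
M(0)=e^{\ell\sigma_3/2}O,\qquad\ell\ge0,\quad O\in\SO(2),
\end{equation}
with $O=I$ if $\ell=0$. Then $\ell$ is the distance from $h_0$ to $I$. We put
\[
\nu=\tanh\ell,\qquad\mu=1+\nu/2 .
\]

We represent a tangent vector $\dot h$ at $h$ by
\[
\eta=(M^*)^{-1}\dot hM^{-1}=\xi+\xi^*,\qquad\xi=\dot MM^{-1}=\sum_{n\ge0}\xi_nz^n .
\]
The hyperbolic length of $\dot h(z)$ is the length of $\eta(z)$ in $\mathfrak p$. Lengths and areas in $\X$ are measured with the inner product $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|_2$ of $L^2(\T,\mathfrak p)$. The vectors $\eta$ given by
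\begin{equation}\label{basis}
\xi=\tfrac12\sigma_3,\quad\tfrac12\sigma_1,\quad z^nF,\quad\tfrac1{\sqrt2}z^n\sigma_3,\quad z^nE\qquad(n\ge1)
\end{equation}
are orthonormal, and their span is dense in the tangent space. Four of them play a special role:
\[
e_0=\sigma_3,\qquad e_1=\sigma_1,\qquad e_2=\cos\theta\,\sigma_1+\sin\theta\,\sigma_2,\qquad e_3=\sqrt2\cos\theta\,\sigma_3 .
\]
Here $e_2$ comes from $zF$ and $e_3$ from $z\sigma_3/\sqrt2$. The numbers $\langle\eta,e_0\rangle$ and $\langle\eta,e_1\rangle$ are the radial and transversal velocities of the centre. For a tangent $2$-plane $\Pi$ with orthonormal basis $\eta_1,\eta_2$, define
\begin{equation}\label{G}
G(\Pi)=\sum_{j=1}^2\Bigl(\frac{1-\nu^2}2\langle\eta_j,e_0\rangle^2+\frac14\langle\eta_j,e_1\rangle^2\Bigr)\in[0,1].
\end{equation}

A \emph{loop} is a map $\Lambda:\R/\Z\to\X$, and a \emph{homotopy} is a map $\Sigma:[0,1]\times\R/\Z\to\X$. Both are required to be Lipschitz in the norm of $\mathcal W$. They are differentiable a.e., because $\mathcal W\cong\ell^1$ is a separable dual space \cite[Chapters 5 and 6]{BL}. So the length $\Len(\Lambda)$ and the area $\Area(\Sigma)$ are defined. By $\int_\Sigma G$ we mean the integral of $G$, evaluated on the tangent plane, against the area element.

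A homotopy from a constant loop to $\Lambda$ is a \emph{spanning disc} of $\Lambda$. Let $\Fill(\Lambda)$ be the infimum of the areas of such discs.

\begin{lemma}\label{cone}
$\Fill(\Lambda)\le\Len(\Lambda)\cdot\max_{t,z}\log\|\Lambda(t)(z)\|$.
\end{lemma}

\begin{proof}
Take $\Sigma(x,t)=\Lambda(t)^x$. This is Lipschitz by the holomorphic functional calculus. For each $z$ it is the geodesic cone with vertex $I$ in $\HH$. So its speed in $x$ is $\log\|\Lambda(t)(z)\|$, and its speed in $t$ is at most that of $\Lambda(t)(z)$.
\end{proof}

\subsection{The area inequality}
We use three smooth maps of $\X$. The first contracts the values of $h$, the second restricts the factor to a smaller disc, and the third contracts the centre:
\[
\mathcal C_\alpha:h\mapsto\psi_\alpha\circ h,\qquad
\mathcal D_\tau:M\mapsto M(e^{-\tau}\,\cdot),\qquad
\mathcal B_\alpha:M\mapsto\psi_\alpha(h_0)^{1/2}M(0)^{-1}M .
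\]
The maps $\mathcal C_\alpha$ and $\mathcal B_\alpha$ are jointly smooth in $(\alpha,h)$, and they move points with speed at most $1$ as $\alpha$ varies. The maps $\mathcal C_\alpha$ and $\mathcal D_\tau$ do not increase lengths. Put $\mathcal R_\tau=\mathcal B_{\tau/2}\mathcal D_\tau$, and define
\begin{align*}
S(\eta)&=\mu\langle\eta,e_0\rangle^2+\bigl(\mu-\tfrac14\bigr)\langle\eta,e_1\rangle^2+\nu\langle\eta,e_2\rangle^2+\tfrac\nu2\langle\eta,e_3\rangle^2,\\
L(\Pi)&=2\mu+G(\Pi)-S(\eta_1)-S(\eta_2).
\end{align*}

\begin{lemma}\label{jacobian}
The map $\mathcal B_\alpha$ multiplies lengths by at most $e^\alpha$. For $0<\tau\le1$, the map $\mathcal R_\tau$ does not increase lengths, and it multiplies area in a tangent plane $\Pi$ by at most $1-\tau L(\Pi)+C\tau^2$.
\end{lemma}

\begin{proof}
Let $\kappa\in[0,\alpha]$ be the distance through which $\psi_\alpha$ moves $h_0$. Up to $\SO(2)$, the map $\mathcal B_\alpha$ multiplies the factor \eqref{adapted} on the left by $e^{-\kappa\sigma_3/2}$. At nearby points the multiplier is different, but it is always constant in $z$. Hence, for $n\ge1$, the coefficient $\xi_n$ is replaced by $e^{-\kappa\sigma_3/2}\xi_ne^{\kappa\sigma_3/2}$. The mean of $\eta$ represents the velocity of the centre, so it changes according to \eqref{stretch}. This proves the first assertion.

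The map $\mathcal D_\tau$ multiplies $\xi_n$ by $e^{-n\tau}$. So the images of the vectors \eqref{basis} under the differential of $\mathcal R_\tau$ are orthogonal. For $\alpha=\tau/2$ we have $\kappa=\nu\tau/2+O(\tau^2)$ uniformly, and the lengths of these images are, in order,
\[
e^{-\tau(1-\nu^2)/2+O(\tau^2)},\qquad e^{-\tau/2},\qquad e^{-n\tau+\kappa},\qquad e^{-n\tau},\qquad e^{-n\tau-\kappa}.
\]
All are at most $1$. Each squared length is at most $1-2c\tau+C\tau^2$, where
\[
c=\tfrac12(1-\nu^2),\quad\tfrac12,\quad1-\tfrac\nu2,\quad1\qquad\text{for }e_0,\ e_1,\ e_2,\ e_3,
\]
and $c=\mu$ for all the other vectors. The squared lengths of the images of $\eta_1$ and $\eta_2$ therefore add up to at most $2-2\tau L(\Pi)+2C\tau^2$. The area factor is at most half of this sum.
\end{proof}

The next lemma is the heart of the proof. It shows that $L\ge1+G$ when the values $\eta_1(z)$ and $\eta_2(z)$ are parallel for every $z$.

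\begin{lemma}\label{key}
Let $\mathbf n:\T\to\mathfrak p$ be a measurable field of unit vectors, and let $P$ be the pointwise orthogonal projection onto $\mathbf n$ in $L^2(\T,\mathfrak p)$. Put $D(\Pi)=\sum_j\|\eta_j-P\eta_j\|_2^2$. Then, for $0<\varepsilon\le1$,
\[
L(\Pi)+\frac3\varepsilon D(\Pi)\ge1-2\varepsilon+G(\Pi).
\]
\end{lemma}

\begin{proof}
Write $\mathbf n=\sum n_i\sigma_i$ and $k=(1+\nu)/2$, so that $\nu\le k\le1$ and $\mu=k+\frac12$. The quadratic form $kn_1^2+\nu(n_1\cos\theta+n_2\sin\theta)^2$ on $\R^2$ has the same eigenvalues as the Gram matrix
\[
\begin{pmatrix}k&\sqrt{k\nu}\cos\theta\\\sqrt{k\nu}\cos\theta&\nu\end{pmatrix}.
\]
These are at most $k+\sqrt\nu\,|\cos\theta|\le k+\frac14+\nu\cos^2\theta$. Consequently
\[
\mu n_3^2+\bigl(\mu-\tfrac14\bigr)n_1^2+\nu(n_1\cos\theta+n_2\sin\theta)^2+\nu n_3^2\cos^2\theta\le\mu+\nu\cos^2\theta .
\]
Write $S=\sum_ic_i\langle\cdot,e_i\rangle^2$. The integral of the left side over $\T$ is $\sum_ic_i\|Pe_i\|_2^2$. Bessel's inequality for the pair $\eta_1,\eta_2$ gives
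\[
\sum_jS(P\eta_j)=\sum_ic_i\sum_j\langle\eta_j,Pe_i\rangle^2\le\mu+\frac\nu2=2\mu-1\le2 .
\]
Since $0\le S\le\frac32\|\cdot\|_2^2$, we also have
\[
S(\eta)\le(1+\varepsilon)S(P\eta)+\frac3\varepsilon\|\eta-P\eta\|_2^2 .
\]
Hence $L-G=2\mu-\sum_jS(\eta_j)\ge1-2\varepsilon-3D/\varepsilon$.
\end{proof}

The term $D$ is supplied by the negative curvature of $\HH$, through the map $\mathcal C_\alpha$.

\begin{proposition}\label{area}
Let $0<\varepsilon\le1$, $0<\tau\le\varepsilon/3$ and $\alpha=3\tau/\varepsilon$. For a homotopy $\Sigma$, put $\Sigma_1=\mathcal C_\alpha\Sigma$ and $\Sigma_2=\mathcal R_\tau\Sigma_1$. Then
\[
\Area(\Sigma)-e^\tau\Area(\Sigma_2)\ge\tau\int_{\Sigma_1}G-\tau\Bigl(2\varepsilon+\frac{C_0\tau}{\varepsilon^2}\Bigr)\Area(\Sigma),
\]
where $C_0$ is an absolute constant.
\end{proposition}

\begin{proof}
At a point $h$ of $\Sigma_1$, let $\mathbf n(z)\in\mathfrak p$ represent the unit radial vector at $h(z)$. Where $h(z)=I$, take $\mathbf n(z)=\sigma_3$. By \eqref{stretch}, the preimage of a tangent vector $\eta$ under the differential of $\mathcal C_\alpha$ has squared length at least
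\[
\|\eta\|_2^2+2\alpha\|\eta-P\eta\|_2^2 .
\]
On the tangent plane of $\Sigma_1$, this quadratic form has determinant at least $1+2\alpha D$. Since $D\le2$,
\[
\Area(\Sigma)\ge\int_{\Sigma_1}(1+2\alpha D)^{1/2}\ge\int_{\Sigma_1}(1+\alpha D-2\alpha^2).
\]
On the other hand, Lemma \ref{jacobian} gives
\[
e^\tau\Area(\Sigma_2)\le\int_{\Sigma_1}(1+\tau-\tau L+C\tau^2).
\]
Subtract, and use Lemma \ref{key} together with $\Area(\Sigma_1)\le\Area(\Sigma)$.
\end{proof}

\subsection{Holonomy}
We now show that $G$ controls the curvature of a family of connections. Put $K=h_0/\tr h_0$, and consider the $1$-form
\[
\varpi=(I-K)\,dY\,K
\]
on $\X$. It takes values in $\mathfrak{sl}_2(\R)$, because $K(I-K)$ is a scalar matrix. Let $\rho$ be a linear map from $\mathfrak{sl}_2(\R)$ to the skew-Hermitian matrices of some size. For a loop $\Lambda$ and $R\ge1$, put $\Hol_R(\Lambda)=g(1)$, where
\[
g'=-R^{-1}\rho\bigl(\varpi(\Lambda')\bigr)g,\qquad g(0)=I .
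\]

\begin{lemma}\label{holonomy}
There is a constant $C_\rho$, depending only on $\rho$, such that every spanning disc $\Sigma$ of $\Lambda$ satisfies
\[
\|\Hol_R(\Lambda)-I\|\le\frac{C_\rho}R\int_\Sigma\sqrt G+\frac{C_\rho}{R^2}\Area(\Sigma).
\]
\end{lemma}

\begin{proof}
The unitary connection $\mathcal A=R^{-1}\rho(\varpi)$ has curvature
\[
\mathcal F(\eta_1,\eta_2)=R^{-1}\rho\bigl(d\varpi(\eta_1,\eta_2)\bigr)+R^{-2}\bigl[\rho(\varpi(\eta_1)),\rho(\varpi(\eta_2))\bigr].
\]
We recall the standard bound $\|\Hol_R(\Lambda)-I\|\le\int_\Sigma\|\mathcal F\|$. If $g(x,t)$ is parallel transport along the loops $\Sigma(x,\cdot)$, then
\[
\partial_t\bigl(g^{-1}(\partial_xg+\mathcal A(\partial_x)g)\bigr)=-g^{-1}\mathcal F(\partial_x,\partial_t)g .
\]
Integrate in $t$, conjugate by parallel transport along $t=0$, and integrate in $x$. This gives the bound for smooth discs. The connection is pulled back from $\HH_0\times\mathfrak{sl}_2(\R)\cong\R^5$, so the bound extends to Lipschitz discs by mollification in $\R^5$.

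It remains to estimate $\mathcal F$ on an orthonormal pair. Let $\eta$ be a unit tangent vector. Its Fourier coefficient $\xi_1$ is bounded, and $\dot Y=M(0)^{-1}\xi_1M(0)$. By \eqref{adapted},
\[
O\dot YO^T=e^{-\ell\sigma_3/2}\xi_1e^{\ell\sigma_3/2},\qquad OKO^T=\frac{e^{\ell\sigma_3}}{2\cosh\ell}.
\]
Thus $\|\dot Y\|\le Ce^\ell$. Moreover,
\[
O\varpi(\eta)O^T=cF+Z,\qquad|c|\le Ce^\ell,\quad\|Z\|\le Ce^{-2\ell}.
\]
The large parts of $\varpi(\eta_1)$ and $\varpi(\eta_2)$ are proportional, so their images under $\rho$ commute. The commutator in $\mathcal F$ is therefore bounded by $C_\rho$.

Differentiating $K$ gives
\[
O\dot KO^T=\frac{\langle\eta,e_0\rangle}{2\cosh^2\ell}\,\sigma_3+\frac{\langle\eta,e_1\rangle}{2\cosh\ell}\,\sigma_1 .
\]
Since $1-\nu^2=\cosh^{-2}\ell$, it follows from \eqref{G} that $\|dK(\eta_j)\|\le Ce^{-\ell}\sqrt{G(\Pi)}$. Hence
\[
\|d\varpi(\eta_1,\eta_2)\|\le2\|dK(\eta_1)\|\,\|dY(\eta_2)\|+2\|dK(\eta_2)\|\,\|dY(\eta_1)\|\le C\sqrt{G(\Pi)} .\qedhere
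\]
\end{proof}

\section{Uniqueness for Sturm-Liouville problems without definiteness}

\subsection{Uniqueness from the transfer matrix}
The following cancellation theorem is the basis of all our results. The case $n=0$ gives uniqueness from the transfer matrix. The general case is needed for Weyl functions and for finite spectrum.

\begin{theorem}\label{closing}
Let $\omega\in\Omega$. Suppose that $T$ is a product, in any order, of finitely many constant matrices in $\SL_2(\R)$ and of $n\ge0$ matrices of the form $I+fF$ with $f\in\mathcal E$. Then $\Gamma$ is equivalent to a polygonal path with at most $n$ sides, each of which is a matrix of rank one. In particular, $T$ is independent of $\lambda$ if and only if $[a,b]$ is a fold.
\end{theorem}

\begin{proof}
{\bf Step 1.} We close the equation up.

After the change of variable $t\mapsto\int_a^t(1+|r|+|q|+|w|)$, we may assume that $r,q,w$ are bounded. The matrix $T^{-1}$ is a product of constant matrices $I+cE$ and $I+cF$, and of $n$ matrices $I+fF$ with $f\in\mathcal E$. We realize these factors one after another on intervals attached to the right of $b$, by a system
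\[
\Phi'=\bigl(r(t)E+\hat q(t,\lambda)F\bigr)\Phi
\]
with $\hat q=q-\lambda w$ on $[a,b]$.

For a constant factor we attach a unit interval with $(r,\hat q)=(c,0)$ or $(0,c)$. These intervals and $[a,b]$ are called \emph{ordinary}. For a factor $I+fF$ we attach three unit intervals with $r=0$, on which $\hat q$ equals $0$, $f(\lambda)$ and $0$. The middle one is called \emph{special} and the other two \emph{idle}. We rescale the whole interval to $[0,1]$. Then $\Phi(0,\lambda)=\Phi(1,\lambda)=I$.

Define $U$ and $u$ as before, put $w=-\partial_\lambda\hat q(\cdot,0)$, and let $\hat\Gamma(t)=\int_0^twuu^T$. Then
\begin{equation}\label{firstorder}
U(t)^{-1}\partial_\lambda\Phi(t,0)=-J\hat\Gamma(t).
\end{equation}
On a special interval, $u$ and $w$ are constant. So $\hat\Gamma$ is $\Gamma$ followed by at most $n$ segments of rank one. It suffices to prove that the signature of $\hat\Gamma$ vanishes. From now on, $C$ may depend on the system.

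{\bf Step 2.} We construct a loop $\Lambda_R$ for each $R\ge1$.

Choose a Lipschitz function $\chi:[0,1]\to[0,1]$ which is $1$ on the special intervals, and $0$ on the ordinary intervals and at $t=0,1$. Choose $c_*>0$ such that $|\hat q(t,\lambda)|\le e^{c_*\sqrt R}$ on the special intervals whenever $|\lambda|\le R$ and $R\ge1$. Put
\[
\beta_R(t)=\tfrac12\log R+c_*\sqrt R\,\chi(t).
\]
For a Lipschitz function $\beta$ with $\beta(0)=\beta(1)$, let $\Lambda_{\beta,R}$ be the loop in $\X$ with factor
\[
M(z)=e^{\beta(t)\sigma_3/2}\,\Phi(t,Rz).
\]
Its velocity is given by
\begin{equation}\label{velocity}
\xi=\tfrac12\beta'\sigma_3+e^\beta rE+e^{-\beta}\hat q(t,Rz)F .
\end{equation}
Put $\Lambda_R=\Lambda_{\beta_R,R}$. For this loop, \eqref{velocity} is $O(\sqrt R)$ uniformly in $t$ and $z$, and the initial point is at distance $\frac12\log R$ from $I$. Lemma \ref{cone} gives
\begin{equation}\label{upper}
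\Len(\Lambda_R)\le C\sqrt R,\qquad\Fill(\Lambda_R)+1\le C_1R
\end{equation}
for some constant $C_1$.

Let $\alpha,\tau\in(0,1]$ and $R'=e^{-\tau}R\ge1$. We claim that
\begin{equation}\label{compare}
\Fill(\Lambda_{R'})\le\Fill(\mathcal R_\tau\mathcal C_\alpha\Lambda_R)+C\sqrt R .
\end{equation}
To see this, we join the two loops by three homotopies. First we decrease the parameter of $\mathcal C$ from $\alpha$ to $0$. Then we decrease the parameter of $\mathcal B$ from $\tau/2$ to $0$. By Lemma \ref{jacobian} and \eqref{upper}, both homotopies have area $O(\sqrt R)$. They end at $\mathcal D_\tau\Lambda_R=\Lambda_{\beta_R,R'}$.

Finally we move $\beta$ linearly from $\beta_R$ to $\beta_{R'}$. The velocity in this direction is $\eta=(\beta_{R'}-\beta_R)\sigma_3$, so the first term of \eqref{velocity} contributes no area. The area element is at most
\[
C\,|\beta_R-\beta_{R'}|\,\Bigl(e^\beta|r|+e^{-\beta}\max_{z\in\T}|\hat q(t,R'z)|\Bigr).
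\]
The last two factors are $O(1)$ and $O(\sqrt R)$ on ordinary intervals. They are $O(\sqrt R)$ and $O(1)$ on special intervals. On idle intervals the last factor vanishes. This proves \eqref{compare}.

{\bf Step 3.} Fix $\rho$ as in Subsection 3.3, and let $g_\rho$ solve
\begin{equation}\label{development}
g_\rho'=\rho(J\hat\Gamma')g_\rho,\qquad g_\rho(0)=I .
\end{equation}
We show that $g_\rho(1)=I$.

Along $\Lambda_R$ we have $h_0=U^Te^{\beta_R\sigma_3}U$, and $Y=-RJ\hat\Gamma$ by \eqref{firstorder}. As $R\to\infty$, the matrix $K$ tends uniformly to $uu^T/|u|^2$. Since $J\hat\Gamma'=wJuu^T$ and $Ju\perp u$, we get $(I-K)J\hat\Gamma'K\to J\hat\Gamma'$ uniformly. Hence
\[
\Hol_R(\Lambda_R)\to g_\rho(1).
\]

Suppose that $\delta=\|g_\rho(1)-I\|>0$. Let $\Sigma$ be a spanning disc of $\Lambda_R$ with $\Area(\Sigma)\le\Fill(\Lambda_R)+1$. Let $\alpha\in(0,1]$ and $\Sigma_1=\mathcal C_\alpha\Sigma$. Then $\Sigma_1$, followed by the homotopy that decreases the parameter of $\mathcal C$ to $0$, again spans $\Lambda_R$. The added homotopy has area $O(\sqrt R)$. For large $R$, Lemma \ref{holonomy}, \eqref{upper} and the Cauchy--Schwarz inequality give
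\[
\frac\delta2\le\frac{C_\rho}R\Bigl(C_1R\int_{\Sigma_1}G\Bigr)^{1/2}+O(R^{-1/2}).
\]
So there are $c_1>0$ and $R_0$, both independent of $\alpha$, such that
\[
\int_{\Sigma_1}G\ge c_1R\qquad(R\ge R_0).
\]

Now fix $\varepsilon$, and then $\tau\le\varepsilon/3$, so small that $(2\varepsilon+C_0\tau/\varepsilon^2)C_1\le c_1/2$. Take $\alpha=3\tau/\varepsilon$. The disc $\Sigma_2=\mathcal R_\tau\Sigma_1$ spans $\mathcal R_\tau\mathcal C_\alpha\Lambda_R$. By Proposition \ref{area} and \eqref{compare},
\[
\Fill(\Lambda_R)-e^\tau\Fill(\Lambda_{e^{-\tau}R})\ge\tfrac12c_1\tau R-C\sqrt R .
\]
Thus, for all large $R$,
\[
\frac{\Fill(\Lambda_R)}R\ge\frac{\Fill(\Lambda_{e^{-\tau}R})}{e^{-\tau}R}+\frac{c_1\tau}4 .
\]
Iterating, we find that $\Fill(\Lambda_R)/R$ is unbounded. This contradicts \eqref{upper}.

{\bf Step 4.} We deduce that the signature vanishes.

Let $\hat\Gamma_1,\hat\Gamma_2,\hat\Gamma_3$ be linear coordinates of $\hat\Gamma$. Multiplication by $J$ maps the symmetric matrices isomorphically onto $\mathfrak{sl}_2(\R)$. So \eqref{development} reads
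\[
g'=\sum_i\hat\Gamma_i'Z_i\,g,
\]
where $Z_1,Z_2,Z_3$ are arbitrary skew-Hermitian matrices of any size. The value $g(1)$ is an entire function of the entries of the $Z_i$. The skew-Hermitian matrices are a real form of the space of all complex matrices. By Step 3, therefore, $g(1)=I$ for all complex $Z_i$.

Given indices $i_1,\dots,i_k$, let $Z_i$ be the matrix of size $k+1$ with entry $1$ at $(j+1,j)$ whenever $i_j=i$, and zeros elsewhere. The $(k+1,1)$ entry of $g(1)$ is the iterated integral with these indices. Hence all iterated integrals of $\hat\Gamma$ vanish.

For $n=0$, Lemma \ref{HLlemma} now shows that $[a,b]$ is a fold. The converse was noted in Section 2.
\end{proof}

\begin{theorem}\label{unique}
Let $\omega,\tilde\omega\in\Omega$. The following are equivalent.
\begin{itemize}
\item[$(1)$] $T(0)^{-1}T(\lambda)=\tilde T(0)^{-1}\tilde T(\lambda)$ for all $\lambda$.
\item[$(2)$] $\Gamma\sim\tilde\Gamma$.
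\item[$(3)$] The mass paths of the reductions $\omega^\flat$ and $\tilde\omega^\flat$ have the same arc-length parametrization.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{V} and Lemma \ref{reduce}, only the implication from (1) to (2) remains. Attach to $\tilde\omega$ intervals with $\tilde w=0$ whose total transfer matrix is $T(0)\tilde T(0)^{-1}$. This adds only a constant piece to $\tilde\Gamma$, and it makes $\tilde T=T$. Now $\omega$, followed by the reversal of $\tilde\omega$, has transfer matrix $I$. Its mass path is $\Gamma$ followed by $\tilde\Gamma$ run backwards. By Theorem \ref{closing}, this path is tree-like.
\end{proof}

\subsection{Uniqueness from the Weyl function and from two spectra}
A \emph{bead path} with $N\ge0$ beads is a polygonal path starting at $0$ with successive sides $W_jx_jx_j^T$, $1\le j\le N$. Here $W_j\neq0$, the $x_j\in\R^2$ are unit vectors, and $x_{j+1}^TJx_j\neq0$. Every polygonal path with sides of rank one is equivalent to a bead path: merge adjacent parallel sides and delete zero sides for as long as possible.

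Since $(Jx_jx_j^T)^2=0$, the solution of \eqref{V} along a bead path ends at
\begin{equation}\label{product}
(I-\lambda W_NJx_Nx_N^T)\cdots(I-\lambda W_1Jx_1x_1^T).
\end{equation}
This polynomial has degree exactly $N$. The same applies to every subpath, so bead paths are reduced.

\begin{lemma}\label{beads}
Suppose that $\Delta$ is a polynomial, possibly zero, for some boundary condition \eqref{BC}. Then $\Gamma^\flat$ is a parametrization of a bead path. If in addition $r\neq0$ a.e., then $[a,b]$ is a fold.
\end{lemma}

\begin{proof}
Multiplying $T$ on both sides by suitable constant matrices in $\SL_2(\R)$, we obtain a matrix
\[
T_1=\begin{pmatrix}t_{11}&\Delta\\t_{21}&t_{22}\end{pmatrix}.
\]
If $\Delta=0$, then $t_{11}t_{22}=1$, so $t_{11}$ and $t_{22}$ are constant. Hence $T_1$ is a constant matrix times some $I+fF$ with $f\in\mathcal E$.

If $\Delta\neq0$, division with remainder gives $f_1,f_2\in\mathcal E$ such that $t_{11}-f_1\Delta$ and $t_{22}-f_2\Delta$ are real polynomials. Three entries of $(I-f_2F)T_1(I-f_1F)$ are then polynomials. The fourth is entire, and it is rational because the determinant is $1$. So this matrix lies in $\SL_2(\R[\lambda])$. By the Euclidean algorithm, it is a product of constant matrices and of matrices $I+fF$ with $f\in\R[\lambda]$.

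In both cases Theorem \ref{closing} applies, and $\Gamma$ is equivalent to a bead path. The first assertion follows from Lemma \ref{reduce}.

If $N\ge1$, there is accordingly a partition $a=t_0<\dots<t_N=b$ such that $w^\flat uu^T$ is a multiple of $x_jx_j^T$ a.e.\ on $(t_{j-1},t_j)$. The nontrivial solution $(y_j,v_j)^T=UJx_j$ for $\lambda=0$ then satisfies
\begin{equation}\label{nodes}
w^\flat y_j=0\quad\text{a.e.\ on }(t_{j-1},t_j).
\end{equation}
On the zero set of $y_j$ we have $v_j\neq0$, and $rv_j=y_j'=0$ a.e. If $r\neq0$ a.e., this zero set is null. Then $w^\flat=0$ a.e., which contradicts $N\ge1$. So $N=0$ in this case, and $[a,b]$ is a fold.
\end{proof}

Fix the boundary condition at $b$. The \emph{Weyl function} is $m(\lambda)=v(a,\lambda)/y(a,\lambda)$, where $(y,v)$ is a nontrivial solution satisfying that condition. The value $\infty$ is allowed.

\begin{theorem}\label{weyl}
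Let $\omega,\tilde\omega\in\Omega$ with $r\neq0$ and $\tilde r\neq0$ a.e., each with a boundary condition at its right endpoint.

$(1)$ If $m=\tilde m$, then $\Gamma\sim\tilde\Gamma$.

$(2)$ Suppose also that both equations are reduced and that $w\neq0$ and $\tilde w\neq0$ a.e. If $m=\tilde m$, then the equations are related by a Liouville transformation. That is, there are an increasing bijection $\varphi:[a,b]\to[\tilde a,\tilde b]$ and a function $g>0$, with $\varphi,\varphi^{-1},g$ absolutely continuous and $g(a)=1$, such that
\[
(\tilde r\circ\varphi)\varphi'=g^2r,\qquad(\tilde w\circ\varphi)\varphi'=g^{-2}w,\qquad\tilde y(\varphi(t),\lambda)=g(t)y(t,\lambda)
\]
for all $\lambda$ and all solutions $y,\tilde y$ with the same initial data.

$(3)$ Keep the assumptions on the coefficients made in $(2)$. Suppose that the two problems have the same eigenvalues, with multiplicities, for the condition $y=0$ at the left endpoint, and also for the condition $py'=0$ there. Then the conclusion of $(2)$ holds after $\tilde p,\tilde q,\tilde w$ are multiplied by a common nonzero real constant.
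\end{theorem}

\begin{proof}
(1) The equality $m=\tilde m$ says that $T^{-1}JB$ and $\tilde T^{-1}J\tilde B$ are parallel for every $\lambda$. Hence $\tilde B^T\tilde TT^{-1}JB\equiv0$. The left side is a function $\Delta$ for the reversal of $\omega$ followed by $\tilde\omega$. By Lemma \ref{beads}, $\tilde TT^{-1}$ is constant. So the normalized transfer matrices agree, and Theorem \ref{unique} applies.

(2) The arc-length functions of $\Gamma$ and $\tilde\Gamma$ have positive derivatives a.e., so their inverses are absolutely continuous. Theorem \ref{unique} therefore gives $\varphi$ as stated, with $\tilde\Gamma\circ\varphi=\Gamma$. Differentiating this identity shows that $\tilde u\circ\varphi$ is parallel to $u$ a.e., and hence everywhere. Thus $\tilde u\circ\varphi=gu$, where $g$ is absolutely continuous, has no zeros, and satisfies $g(a)=1$.

The formula for $\tilde w$ follows. The formula for $\tilde r$ follows from $u_1u_2'-u_2u_1'=r$. Finally, $\tilde V\circ\varphi=V$ by \eqref{V}, and the solution with initial vector $c$ is $y=u^TVc$.

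(3) By Lemma \ref{beads}, none of the four functions $\Delta$ vanishes identically. Hadamard's theorem gives $m=c\tilde m$ for a real constant $c\neq0$. Multiplying $\tilde p,\tilde q,\tilde w$ by $c$ preserves the solutions $\tilde y$ and the folds. If the condition at $\tilde b$ is rescaled accordingly, it multiplies $\tilde m$ by $c$. Now apply (2).
\end{proof}

\section{Applications to Sturm-Liouville problems of Atkinson type}

Following \cite{KWZ,RZ}, and allowing masses of either sign, we say that $\omega$ is of \emph{Atkinson type} if there is a partition $a=a_1<b_1<\dots<a_N<b_N=b$, with $N\ge1$, such that
\begin{align*}
r&=0\ \text{ on }[a_j,b_j],& W_j&:=\int_{a_j}^{b_j}w\neq0,\\
q=w&=0\ \text{ on }[b_j,a_{j+1}],& P_j^{-1}&:=\int_{b_j}^{a_{j+1}}r\neq0 .
\end{align*}
Put $Q_j=\int_{a_j}^{b_j}q$. A solution is constant on each $[a_j,b_j]$, and its values satisfy \eqref{discrete}. The transfer matrix is the alternating product of the matrices
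\begin{equation}\label{atk}
I+(Q_j-\lambda W_j)F\qquad\text{and}\qquad I+P_j^{-1}E .
\end{equation}

\begin{theorem}\label{finite}
Let $\omega\in\Omega$, and let $\omega^\flat$ be a reduction of $\omega$. The following are equivalent.
\begin{itemize}
\item[$(1)$] For some boundary condition \eqref{BC}, the spectrum is finite $($possibly empty$)$ or equal to $\C$.
\item[$(2)$] There are a finite partition $a=t_0<\dots<t_k=b$ and nontrivial real solutions $(y_j,v_j)$ for $\lambda=0$ such that $w^\flat y_j=0$ a.e.\ on $(t_{j-1},t_j)$ for each $j$.
\item[$(3)$] $T=S_1\hat TS_0$, where $S_0,S_1\in\SL_2(\R)$ are constant, and $\hat T$ is either $I$ or the transfer matrix of an equation of Atkinson type.
\item[$(4)$] $T$ is a polynomial in $\lambda$.
\item[$(5)$] For every boundary condition \eqref{BC}, the spectrum is finite or equal to $\C$.
\end{itemize}
\end{theorem}

The matrices $S_0$ and $S_1$ only change the boundary conditions. So every problem \eqref{SL}--\eqref{BC} with finite spectrum is equivalent to a discrete one.

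\begin{proof}
If (1) holds, then $\Delta$ is a polynomial by Hadamard's theorem. Lemma \ref{beads} shows that either $w^\flat=0$ a.e.\ or \eqref{nodes} holds. This gives (2).

Assume (2). We have $y_j=u^Tc_j$ for some $c_j\in\R^2\setminus\{0\}$. So on $(t_{j-1},t_j)$, the vector $u$ is orthogonal to $c_j$ at almost every point where $w^\flat\neq0$. Hence $\Gamma^\flat$ moves there along a fixed line of rank one. It follows that $\Gamma$ is equivalent to a bead path, and that $T(0)^{-1}T$ has the form \eqref{product}.

Let $O_j\in\SO(2)$ have first row $x_j^T$. Then
\[
I-\lambda W_jJx_jx_j^T=O_j^{-1}(I-\lambda W_jF)O_j .
\]
The upper right entry of $O_{j+1}O_j^{-1}$ is $x_{j+1}^TJx_j\neq0$; call it $P_j^{-1}$. Therefore
\[
O_{j+1}O_j^{-1}=(I+c'F)(I+P_j^{-1}E)(I+cF)
\]
for some real $c$ and $c'$. Substituting into \eqref{product} gives an alternating product of the matrices \eqref{atk}, with constant matrices at both ends. This proves (3).

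The implications $(3)\Rightarrow(4)\Rightarrow(5)\Rightarrow(1)$ are immediate.
\end{proof}

In the situation of Theorem \ref{finite}, let $N$ be the number of beads of $\Gamma^\flat$, and let $t_0,\dots,t_N$ be as in \eqref{nodes}. Let $y_A$ and $y_B$ be nontrivial solutions for $\lambda=0$ that satisfy the left and the right condition in \eqref{BC}, respectively. Put $\epsilon_A=1$ if $N\ge1$ and $w^\flat y_A=0$ a.e.\ on $(t_0,t_1)$, and put $\epsilon_A=0$ otherwise. Define $\epsilon_B$ in the same way, using $y_B$ and $(t_{N-1},t_N)$.

\begin{corol}\label{count}
Let $\omega\in\Omega$.

$(1)$ The spectrum of \eqref{SL}--\eqref{BC} is $\C$ if and only if $0$ is an eigenvalue and its eigenfunction $y$ satisfies $w^\flat y=0$ a.e.\ on $[a,b]$.

$(2)$ If the spectrum is finite, then the number of eigenvalues, counted with multiplicity, is $N-\epsilon_A-\epsilon_B$.
\end{corol}

\begin{proof}
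An eigenfunction as in (1) solves the problem for $\omega^\flat$ at every $\lambda$, and $\omega^\flat$ has the same transfer matrix as $\omega$. This proves sufficiency in (1).

For the remaining assertions, Theorem \ref{finite} applies. Put $c_A=JA$ and $c_B=U(b)^{-1}JB$. We may take $y_A=u^Tc_A$ and $y_B=u^Tc_B$, and we have
\[
\Delta(\lambda)=c_B^TJ\,V(b,\lambda)\,c_A,
\]
with $V(b,\lambda)$ given by \eqref{product}. Now $\epsilon_A=1$ means $x_1^Tc_A=0$, and then the factor with $j=1$ can be deleted. Likewise, $\epsilon_B=1$ means $x_N^Tc_B=0$, and then the factor with $j=N$ can be deleted.

Consecutive $x_j$ are not parallel. So if $N-\epsilon_A-\epsilon_B\ge1$, this number is the degree of $\Delta$. Otherwise $\Delta$ is the constant $c_B^TJc_A$. If $N\ge1$ and $N-\epsilon_A-\epsilon_B=0$, then $c_A$ and $c_B$ are not parallel, so this constant is nonzero.

Two cases remain: $N=0$, and $N=\epsilon_A=\epsilon_B=1$. In both, $w^\flat y_A=0$ a.e., and in the second $\Delta=0$. Both assertions follow.
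\end{proof}

For coefficients in the classical sense, where $p$ is real-valued, there is a simple alternative.

\begin{corol}\label{infinite}
Let $\omega\in\Omega$ with $r\neq0$ a.e. Exactly one of the following holds.
\begin{itemize}
\item[$(1)$] $[a,b]$ is a fold, and for every boundary condition \eqref{BC} the spectrum is empty or equal to $\C$.
\item[$(2)$] For every boundary condition \eqref{BC} there are infinitely many eigenvalues, and they have no finite accumulation point.
\end{itemize}
The second case holds whenever $\int_a^bwy^2\neq0$ for some real solution $y$ with $\lambda=0$. For example, it holds if $q=0$ and $\int_a^bw\neq0$.
\end{corol}

\begin{proof}
If $[a,b]$ is a fold, then $T$ is constant and $\Gamma(b)=0$. Otherwise, by Lemma \ref{beads}, $\Delta$ is never a polynomial. It is then a nonzero function in $\mathcal E$ with infinitely many zeros.
\end{proof}

\section{Conclusions and comparisons with the definite, complex and vector cases}

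(i). Comparison with the definite cases.

If $w\ge0$, then $\tr\Gamma$ is non-decreasing, so every equation is reduced. Theorem \ref{unique} then becomes the uniqueness theorem of de Branges for the Hamiltonians $wuu^T$. If $0<p<\infty$, every equation is again reduced. Indeed, by \cite{AM}, an interval on which $w$ is not a.e.\ zero carries a Dirichlet problem with infinite discrete spectrum, so it is not a fold. Thus cancellation is absent from both the right-definite and the left-definite theory. Our results show that, as far as uniqueness is concerned, it is the only new phenomenon when both kinds of definiteness are dropped.

(ii). Comparison with complex coefficients and higher dimension.

Theorem \ref{closing} needs real coefficients. Take $r=w=e^{it}$ and $q=0$ on $[0,2\pi]$, and put $X(t)=\int_0^te^{is}\,ds$. Then
\[
\Phi(t,\lambda)=\exp\bigl(X(t)(E-\lambda F)\bigr),
\]
so $T\equiv I$. But the upper left entry of $\Gamma$ is $X$, which runs once around a circle. Hence $\Gamma$ is not tree-like.

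The theorem also fails for the system $-(Py')'=\lambda Wy$ in dimension two, even with real symmetric coefficients. Take
\[
P(t)^{-1}=W(-t)=\begin{pmatrix}\cos t&\sin t\\\sin t&-\cos t\end{pmatrix},
\]
and consider the system on $[0,2\pi]$. Identify $\R^2$ with $\C$. For real $\lambda$, the pair $(y,\overline{Py'})$ solves the complex equation above. So the transfer matrix is the identity for all $\lambda$, while $\int_0^tW$ runs once around a circle. Unlike the reduction to a discrete problem in \cite{RZ}, the cancellation theorem therefore does not extend to higher dimension without further assumptions.

(iii). Comparison of boundary conditions.

Theorem \ref{unique} involves no boundary condition, but Theorem \ref{finite} needs separated ones. To see this, take $-y''=\lambda y$ on $[0,1]$, with transfer matrix $T_0$. Follow it by one bead and then by its own reversal. The resulting transfer matrix $T_0^{-1}(I-\lambda F)T_0$ is not a polynomial. Its trace is $2$, so the antiperiodic problem has no eigenvalues. A classification for coupled conditions would have to allow cancellation across the two endpoints, and we have not proved one. The asymptotic distribution of the eigenvalues in Corollary \ref{infinite} is also left open.

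\end{document}
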